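\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\title{When Testing Beats Learning:\\ A Characterization for Distribution-Free Testing with Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the hypothesis classes that can be tested with polynomially fewer samples than are needed to learn them, in the distribution-free sample-based model. A class of VC dimension $d$ is testable with $d^{1-\Omega(1)}$ samples if and only if, on every list of $O(d)$ points, it is covered by $\exp(d^{1-\Omega(1)})$ systems of constant-size constraints whose solutions are close to the class. So whenever any tester, even a two-sided one, saves a polynomial factor, the birthday paradox and a union bound also save a polynomial factor. The main step is a container theorem for hypergraphs with edges of unrestricted size.
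\end{abstract}

\tableofcontents

\section{Introduction}

Checking that a hypothesis class fits the data sounds easier than finding the hypothesis that fits. For many classes it is not. This paper explains the exceptions.

Fix a class $\cH$ of $\{\pm1\}$-valued functions with VC dimension $d$. A \emph{distribution-free sample-based} tester sees examples $(x,f(x))$, with $x$ drawn from an unknown distribution $\cD$. It must tell whether $f\in\cH$ or $f$ is $\epsilon$-far from $\cH$ under $\cD$. For constant $\epsilon$, learning $\cH$ takes $\Theta(d)$ examples, and $O(d)$ examples also suffice for testing. Goldreich, Goldwasser and Ron \cite{GGR98} asked when testing is cheaper, and the question was put in its present form in \cite{BFH21}:
\begin{quote}
\emph{For which classes is the sample complexity of testing much smaller than the VC dimension?}
\end{quote}

For halfspaces there is no saving at all \cite{CFHPS26}. For monotone functions and juntas the saving is polynomial \cite{BFH21,BHK26}. It is achieved by the \emph{trivial tester}, which accepts when some member of $\cH$ agrees with all the examples.

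These two savings have a common explanation. A function that is far from monotone has many disjoint violating pairs, and by the birthday paradox a small sample contains one. The $k$-juntas on $n$ variables are a union of $\binom nk$ subclasses, one for each set of relevant variables. Each subclass is defined by constraints on pairs of points, so the birthday paradox refutes each one, and a union bound refutes them all. Let us give this recipe a name.

Fix a list $X=(x_1,\dots,x_N)$ of points, with repetitions allowed. A \emph{pattern} is a partial function $\pi$ from $[N]$ to $\{\pm1\}$, and its size is $|\dom\,\pi|$. We identify $h\in\cH$ with the total pattern $i\mapsto h(x_i)$, and write
\[
\dist(\pi,\cH):=\frac1N\min_{h\in\cH}\big|\{i\in\dom\,\pi: h(x_i)\ne\pi(i)\}\big| .
\]

\begin{definition}[Local Cover]\label{def:cover}
A \emph{$j$-local rulebook} is a set $\cG$ of nonempty ``forbidden'' patterns, each of size at most $j$. A pattern \emph{obeys} $\cG$ if it extends no member of $\cG$. The rulebook is \emph{$\epsilon$-sound} if every pattern $\pi$ that obeys it has $\dist(\pi,\cH)\le\epsilon$. A \emph{$(j,\epsilon)$-local cover} of $\cH$ on $X$ is a collection of $\epsilon$-sound $j$-local rulebooks such that every $h\in\cH$ obeys at least one of them.
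\end{definition}

Monotone functions have a $(2,0)$-local cover of size $1$, and $k$-juntas have one of size $\binom nk$. When $N=O(d)$, every class has a $(1,0)$-local cover of size $\exp(O(d))$, with one rulebook for each restriction of a hypothesis to $X$. We prove that testing beats learning by a polynomial factor exactly when this last exponent can be improved by a polynomial factor.

\begin{theorem}\label{thm:main}
Let $\cH_1,\cH_2,\dots$ be classes with finite VC dimensions $d_n\to\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is $\delta>0$ such that, for every $\epsilon>0$, $\cH_n$ has a distribution-free sample-based tester, with two-sided error allowed, that uses $O_\epsilon(d_n^{1-\delta})$ samples.
\item[(b)] There are $j\in\mathbb N$ and $\delta'\in(0,1)$ such that, for all $\epsilon>0$ and $K\ge1$, $\cH_n$ has a $(j,\epsilon)$-local cover of size $\exp(O_{\epsilon,K}(d_n^{1-\delta'}))$ on every list of $\lceil Kd_n\rceil$ points.
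\end{enumerate}
Given (a), one can take $j=O(1/\delta)$ in (b). Given (b), the trivial tester achieves (a) with $\delta=\delta'/j$.
\end{theorem}

The substance is that (a) implies (b). Its quantitative form is \cref{thm:structure}, which makes no assumption on the VC dimension.

\paragraph*{Comparison to prior work.}
Earlier general results give sufficient conditions, in one direction or the other. Blais, Ferreira Pinto Jr.\ and Harms \cite{BFH21} prove lower bounds when there is a large set all of whose moderately sized subsets are shattered. Chen, Ferreira Pinto Jr., Harms, Patel and Servedio \cite{CFHPS26} remove a logarithmic factor from this bound for halfspaces, and prove upper bounds from stable compression schemes. Exact rates are known for some individual classes \cite{BHK26,Wan26}. The general question was recently raised again in \cite{Fei26}. We know of no earlier condition that is both necessary and sufficient for a polynomial saving.

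The implication from (b) to (a) is a standard birthday argument. Under the uniform distribution, arguments of this kind turn constant-query testers into sample-based testers \cite{GR16,FLV15}, and \cite{FLV15} also treats unions of properties. \cref{thm:main} supplies a converse in the distribution-free model.

Our main tool, \cref{thm:containers}, is in the tradition of hypergraph containers \cite{BMS15,ST15}, which Blais and Seth \cite{BS23} brought to property testing. In the usual container theorems, the bounds deteriorate as the edges get larger. Here the edges are minimal inconsistent samples, which may have size $d^{0.99}$. Campos and Samotij \cite{CS24} have a variant that allows arbitrary edge sizes, but its conclusion is a bound on the probability that a random set is independent, whereas we need constant-size constraints. Our proof borrows the peeling procedure of spread approximations \cite{KZ24} and the hypercontractivity of global functions \cite{KLLM24,KLM23}. The passage from two-sided testers to the trivial tester uses moment matching, as in \cite{RRSS09,BFH21}.

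\paragraph*{Qualitative significance, and what is left open.}
First, the theorem replaces a question about all algorithms with a question about the class alone. Condition (b) involves no probability, and the cover does not depend on the function being tested.

Second, large certificates of non-membership are never essential for a polynomial saving. A class may have no small certificates at all. Yet if it is testable with $d^{0.99}$ samples, then $d^{1-\Omega(1)}$ bits of advice about a hypothesis confine it to a subclass with certificates of constant size.

Third, the theorem has a converse reading. If a class has no small local covers, then no tester saves a polynomial factor, however cleverly it uses two-sided error.

The theorem concerns constant $\epsilon$ and polynomial savings. It does not describe logarithmic savings, such as those for functions of bounded support \cite{FH26,Wan26}. The bound $j=O(1/\delta)$ is optimal (\cref{rem:tight}), but our $\delta'$ is only $\exp(-O(\frac1\delta\log\frac2\delta))$, so we do not determine the exact testing exponent.

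\section{Structure Theorem Proof}\label{sec:structure}

\begin{definition}[Testing]
An \emph{$\epsilon$-tester} for $\cH$ receives independent examples $(x,f(x))$ with $x\sim\cD$. For every $f$ and $\cD$, with probability at least $2/3$, it accepts if $f\in\cH$, and it rejects if $\inf_{h\in\cH}\bP_{x\sim\cD}[f(x)\neq h(x)]>\epsilon$.
\end{definition}

\begin{theorem}[Structure]\label{thm:structure}
For every $\delta\in(0,1)$ there are $j=O(1/\delta)$, $\delta'>0$ and $C\ge1$ such that the following holds for every $\epsilon\in(0,1)$ and all $N\ge N_0(\delta,\epsilon)$. If $\cH$ has an $(\epsilon/C)$-tester using at most $N^{1-\delta}$ samples, then $\cH$ has a $(j,\epsilon)$-local cover of size at most $\exp(N^{1-\delta'})$ on every list of $N$ points.
\end{theorem}

Throughout this section $N$ is large, and constants in $O(\cdot)$ may depend on $\delta$ and $\epsilon$. A \emph{$p$-random subset} keeps each element independently with probability $p$.

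The proof has three steps. The first disposes of two-sided error. Call a pattern \emph{proper} if $\pi(i)=\pi(i')$ whenever $i,i'\in\dom\,\pi$ and $x_i=x_{i'}$.

\begin{lemma}\label{lem:twosided}
For a suitable $C=C(\delta)$, the hypothesis of \cref{thm:structure} implies the following. If $\pi$ is proper and $\dist(\pi,\cH)\ge\epsilon/2$, then with probability at least $1/2$, no member of $\cH$ agrees with $\pi$ on an $N^{-\delta/2}$-random subset of $\dom\,\pi$.
\end{lemma}

This is a routine moment-matching argument, which we give in \cref{app:tech}. The second step is the heart of the paper. It will be applied to the sets on which hypotheses agree with one fixed pattern.

\begin{theorem}[Containers]\label{thm:containers}
For every $\delta\in(0,1)$ there are $j=O(1/\delta)$ and $c=\Omega(\delta^3)$ such that the following holds for every $\epsilon>0$ and all $N\ge N_0(\delta,\epsilon)$. Let $\cF$ be a nonempty finite family, with repetitions allowed, of subsets of a set $\Omega$ with $|\Omega|\le N$. Call a set a \emph{face} if it is contained in a member of $\cF$. Suppose that
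\begin{equation}\label{eq:hyp}
\bP\big[\text{an $N^{-\delta}$-random subset of $\Omega\setminus V$ is a face}\big]\le \tfrac12
\end{equation}
for every $V$ with $|V|\le\epsilon N$. Then there are a subfamily $\cF'$ with $|\cF'|\ge\exp(-N^{1-c})|\cF|$ and at least $\epsilon N/(2j)$ disjoint nonempty subsets of $\Omega$, each of size at most $j$, none of which is contained in any member of $\cF'$.
\end{theorem}

The third step produces rulebooks that work against all far patterns at once. We do it first, and then prove \cref{thm:containers} in \cref{sec:containers}.

\subsection{From Containers to Local Covers}

Take $j\geq 2$ and $c$ from \cref{thm:containers} with $\delta/2$ in place of $\delta$, and put
\[
a:=\frac{c}{2(j+1)^{j+1}},\qquad R_i:=\big\lceil N^{a(j+1)^i}\big\rceil\quad(1\le i\le j).
\]
It suffices to prove the following claim: \emph{every nonempty set $\cF$ of restrictions of $\cH$ to $X$ has a subset of relative size $\exp(-O(N^{1-a}))$ whose members all obey one $\epsilon$-sound $j$-local rulebook.} Indeed, there are at most $2^N$ restrictions. Removing such subsets repeatedly exhausts them within $(N+1)\exp(O(N^{1-a}))$ rounds, which proves \cref{thm:structure} with $\delta'=a/2$.

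View a pattern as a set of \emph{literals} $(i,b)\in[N]\times\{\pm1\}$. Let $\cG_0$ forbid the improper patterns of size two. All hypotheses obey $\cG_0$. We shrink $\cF$ while maintaining a further rulebook $\cG$, initially empty. All current members of $\cF$ obey $\cG$, and no member of $\cG$ contains another. To \emph{insert a batch} means to add to $\cG$ some disjoint patterns that obey $\cG$, and then delete the members that strictly contain one of them.

A \emph{sunflower} is a collection of sets whose pairwise intersections all equal one set, the \emph{kernel}. Removing the kernel from each set leaves the \emph{petals}. Repeat the first applicable operation below.
\begin{enumerate}
\item Suppose that for some $i\ge2$, $\cG$ contains a sunflower of $R_i$ patterns of size $i$ with a nonempty kernel. Take the least such $i$.
\begin{enumerate}
\item If at most an $N^{-2}$ fraction of $\cF$ contains the kernel, discard that fraction and insert the kernel.
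\item Otherwise keep only the members that contain the kernel, and insert the $R_i$ petals.
\end{enumerate}
\item Suppose that $\cG\cup\cG_0$ is not $\epsilon$-sound. Take a pattern $\pi$ that obeys it and has $\dist(\pi,\cH)>\epsilon$. Erasing at most $\epsilon N/2$ positions leaves a proper pattern at distance at least $\epsilon/2$. So by \cref{lem:twosided}, \cref{thm:containers} applies, with parameters $\delta/2$ and $\epsilon/2$, to $\Omega=\dom\,\pi$ and the sets on which members of $\cF$ agree with $\pi$. Pass to the resulting subfamily, and insert the restrictions of $\pi$ to the resulting disjoint sets. There are at least $\epsilon N/(4j)$ of them.
\end{enumerate}
Each batch obeys $\cG$: its patterns are proper subsets of members of $\cG$ in Operation 1, and subsets of $\pi$ in Operation 2. The surviving members of $\cF$ contain none of them. When no operation applies, $\cG\cup\cG_0$ is $\epsilon$-sound. It remains to bound the number of operations.

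Patterns of size $i\geq 2$ are inserted only when $\cG$ has no sunflower of $R_i$ patterns of size $i$ with nonempty kernel. At such a time, the Erd\H{o}s--Rado lemma \cite{ER60} shows that each literal lies in at most $j!R_i^j$ members of size $i$. A batch adds at most one to this count. So at all times, and also for $i=1$, each literal lies in at most $D_i:=j!R_i^j+1$ members of size $i$.

Let $s_i$ be $2N$ plus the total number of patterns of size at most $i$ ever inserted. At most $2ND_i$ patterns of size $i$ are present at once, and each inserted smaller pattern deletes at most $D_i$ of them. Hence $s_i\le(D_i+1)s_{i-1}$, the process terminates, and
\[
s_i=O\big(N^{1+a((j+1)^{i+1}-(j+1))}\big).
\]
In particular $s_j=O(N^{1+c/2})$ and $s_{i-1}/R_i=O(N^{1-2a})$. We can now add up the decrease in $\ln|\cF|$.
\begin{itemize}
\item Operation 1(a) occurs at most $s_j$ times and costs at most $2N^{-2}$ each time.
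\item Operation 1(b) occurs at most $\sum_i s_{i-1}/R_i=O(N^{1-2a})$ times and costs at most $2\ln N$ each time.
\item Operation 2 occurs at most $4js_j/(\epsilon N)=O(N^{c/2})$ times and costs at most $N^{1-c}$ each time.
\end{itemize}
The total is $O(N^{1-a})$. This proves the claim and \cref{thm:structure}.

\subsection{Proof of the Container Theorem}\label{sec:containers}

It is enough to find \emph{some} number of forbidden sets, as long as the cost per set is polynomially small.

\begin{lemma}[Cheap Forbidden Sets]\label{lem:cheap}
There are $j=O(1/\delta)$ and $c=\Omega(\delta^3)$ such that the following holds for large $N$. Suppose \eqref{eq:hyp} holds whenever $|V|\le N^{1-\delta/8}$. Then, for some $k\ge1$, there are a subfamily $\cF'$ with $|\cF'|\ge\exp(-kN^{-c})|\cF|$ and $k$ disjoint nonempty subsets of $\Omega$, each of size at most $j$, none of which is contained in any member of $\cF'$.
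\end{lemma}

To deduce \cref{thm:containers}, apply the lemma, pass to $\cF'$, delete the $k$ sets from $\Omega$ and from the members of $\cF'$, and repeat. Passing to a subfamily preserves \eqref{eq:hyp}, so we can continue until more than $\epsilon N/2$ elements have been deleted. The values of $k$ then sum to a number between $\epsilon N/(2j)$ and $N$, as required.

\subsubsection{Proof Overview}

Think of $F\in\cF$ as unknown. We see a random sample of $F$ and receive a short advice string. Our goal is to name many disjoint small sets, almost none of which lies inside $F$.

Let $W$ be a sample of $F$, and let $Z$ be a much sparser sample of $\Omega$. By \eqref{eq:hyp}, $W\cup Z$ is often not a face. Repair it by deleting as few points of $Z$ as possible. The first observation is that a deleted point is almost never in $F$. The points of $Z\cap F$ amount to a tiny increase in the density of $W$, and for most densities such an increase barely changes the cost of the repair.

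So the sample points to elements outside $F$, but perhaps to too few of them. There are two possible reasons. The first is that $x$ is deleted only when $W$ happens to contain a particular small set $I$, such as the partner of $x$ in a matching. In that case we name the set $\{x\}\cup I$, which is not inside $F$ \emph{whether or not} $I$ was sampled. Hypercontractivity shows that, once $I$ is supplied, almost any sufficiently dense sample of $F$ gives evidence against $x$.

The second reason is that the deleted points may concentrate on a small set. In that case we put the set in the advice and exclude it from $Z$. The expected repair cost then drops by a polynomial factor. It cannot drop below $1/2$, so this happens only a constant number of times.

\subsubsection{Proof}

Set
\[
p:=N^{-\delta},\quad q_0:=N^{-2\delta/3},\quad Q:=N^{-\delta/3},\quad r:=N^{\delta/12},\quad \eta:=N^{-\delta/20},
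\]
\[
j:=\lfloor 24/\delta\rfloor+1,\quad P:=\lceil20/\delta\rceil+1,\quad R:=N^{\delta/(10jP)},\quad M_t:=N^{1-\delta/4}R^t\quad(1\le t\le jP).
\]
The word ``face'' always refers to the original family $\cF$. In Steps 1--3 we fix $F\in\cF$, and $W_u$ denotes a $u$-random subset of $F$.

\paragraph*{Step 1: Deleted points are rarely in $F$.}
For a face $W$ and a set $Z\subseteq\Omega$, define
\[
b(W,Z):=\min\{|Y|:\ Y\subseteq Z,\ W\cup(Z\setminus Y)\text{ is a face}\},
\]
and let $Y(W,Z)$ be a minimizer, chosen by a fixed rule that does not depend on $F$. The function $b$ is nondecreasing in $W$. For $|V|\le N^{1-\delta/8}$, let $Z$ be an independent $p$-random subset of $\Omega\setminus V$ and put $G(V,u):=\E\, b(W_u,Z)$. By \eqref{eq:hyp},
\begin{equation}\label{eq:range}
1/2\le G(V,u)\le N .
\end{equation}

Suppose $x\in F$ lies in $Y(W,Z)$. Then $x\in Z\setminus W$, and
\[
b(W\cup\{x\},Z\setminus\{x\})\ \ge\ b(W,Z)\ \ge\ b(W,Z\setminus\{x\})+1 .
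\]
On the other hand, differentiating a product measure gives
\[
\partial_uG(V,u)=\sum_{x\in F}\E\big[b(W_u\cup\{x\},Z)-b(W_u\setminus\{x\},Z)\big],
\]
where every difference is nonnegative. Each $x$ is in $Z$ with probability at most $p$ and outside $Z$ with probability at least $1/2$, independently of everything else. Therefore
\begin{equation}\label{eq:russo}
\E\,|F\cap Y(W_u,Z)|\le 2p\,\partial_uG(V,u).
\end{equation}

Fix $V$ and a density $q\in[2^{-P}q_0,q_0]$. For a face $W$, define $f_x(W)\in[0,1]$ as follows. Choose $u$ uniformly in $[q/2,q]$, let $W'$ be a $(u/q)$-random subset of $W$, and let $f_x(W)$ be the probability that $x\in Y(W',Z)$. The function $f_x$ depends on $(V,q)$ but not on $F$. Write
\[
\bar G:=\sum_x\E f_x(W_q)=\frac2q\int_{q/2}^qG(V,u)\,du .
\]
Call $(V,q)$ \emph{stable} if $G(V,q/2)\ge\eta\, G(V,q)$. In that case $G(V,q)\le\bar G/\eta$, and integrating \eqref{eq:russo} gives
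\begin{equation}\label{eq:valid}
\sum_{x\in F}\E f_x(W_q)\le\frac{4p}{q}\,G(V,q)=O\big(N^{-\delta/3}\eta^{-1}\big)\,\bar G=o(\eta^2)\,\bar G .
\end{equation}

\paragraph*{Step 2: Splitting each $f_x$ into small reasons.}
For each $x$, start with $\phi:=f_x$ on the subsets of $F$. While $\E\phi(W_q)\ge N^{-2}$, choose $I\subseteq F$ maximizing $r^{-|I|}\,\E\phi(W_q\cup I)$ and define
\[
h_{x,I}(W):=\phi(W\cup I)\quad(W\subseteq F\setminus I),\qquad
\alpha_{x,I}:=\E h_{x,I}(W_q\setminus I),\qquad w(x,I):=q^{|I|}\alpha_{x,I}.
\]
Then set $\phi$ to zero on all supersets of $I$ and continue. No set $I$ is chosen twice, so the process stops. By maximality, $1\ge\alpha_{x,I}\ge r^{|I|}N^{-2}$. Hence $|I|\le j-1$ and $\alpha_{x,I}\ge N^{-2}$. Maximality also gives
\begin{equation}\label{eq:global}
\E\, h_{x,I}\big((W_q\setminus I)\cup J\big)\le r^{|J|}\alpha_{x,I}\qquad\text{for all }J\subseteq F\setminus I .
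\end{equation}
By construction,
\begin{equation}\label{eq:decomp}
f_x(W)\ge\sum_I\ind{I\subseteq W}\,h_{x,I}(W\setminus I),
\qquad 0\le \E f_x(W_q)-\sum_Iw(x,I)\le N^{-2}.
\end{equation}
We call $w(x,I)$ the \emph{weight} of the pair $(x,I)$.

A function satisfying \eqref{eq:global} can be estimated from one denser sample. We prove this in \cref{app:tech}.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $S$ be a $Q$-random subset of a finite set, and let $W$ be a $(q/Q)$-random subset of $S$, where $0<q\le q_0$. Let $h$ take values in $[0,1]$, with $\alpha:=\E h(W)\ge N^{-2}$ and $\E h(W\cup J)\le r^{|J|}\alpha$ for all $J$. Then
\[
\E\,\big|\E[h(W)\mid S]-\alpha\big|=o(\eta)\,\alpha ,
\]
where the $o(\eta)$ term depends only on $N$ and $\delta$.
\end{lemma}

\paragraph*{Step 3: Choosing the advice.}
Given $(V,q)$, a set $A\supseteq V$ and a number $M$, call $(A,M)$ \emph{wide} if the following holds. For every $U\subseteq\Omega\setminus A$ with $|U|\le M$, the pairs $(x,I)$ with
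\[
x\notin A\qquad\text{and}\qquad(\{x\}\cup I)\cap U=\emptyset
\]
have total weight at least $\eta\bar G$.

We search for a stable $(V,q)$ together with a wide $(A,M_t)$. Start with $V=A=\emptyset$, $q=q_0$ and $t=1$, and proceed in phases.
\begin{enumerate}
\item If $(V,q)$ is not stable, halve $q$ and end the phase.
\item Otherwise, do the following up to $j$ times. If $(A,M_t)$ is wide, stop the search. If it is not, add a violating set $U$ to $A$ and increase $t$ by one.
\item If all $j$ attempts failed, set $V:=A$, halve $q$, and end the phase.
\end{enumerate}

We claim that each completed phase multiplies $G(V,q)$ by at most $2j\eta$. This is clear for an unstable phase. Otherwise, consider a pair $(x,I)$ with $x$ outside the final set $A$. The $j$ violating sets are disjoint and $|I|\le j-1$, so $\{x\}\cup I$ misses one of them. Such pairs therefore have total weight less than $j\eta\bar G$. By \eqref{eq:range} and \eqref{eq:decomp},
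\[
\sum_{x\notin A}\E f_x(W_q)\le j\eta\bar G+N^{-1}\le 2j\eta\bar G .
\]
Since $b(W,Z\setminus A)\le|Y(W,Z)\setminus A|$, it follows that
\[
G(A,q/2)\le\frac2q\int_{q/2}^qG(A,u)\,du\le 2j\eta\bar G\le 2j\eta\,G(V,q),
\]
which proves the claim.

During the first $P$ phases, $|A|\le 2M_{jP}\le N^{1-\delta/8}$, so \eqref{eq:range} remains valid. As $N(2j\eta)^P<1/2$, the search stops within $P$ phases. When it stops, $t\le jP$ and
\[
|A|\le\sum_{s<t}M_s\le 2M_t/R .
\]
The \emph{advice} for $F$ is the tuple $(t,V,q,A,F\cap A,g)$, where $g$ is the power of two with $g\le\bar G<2g$.

\paragraph*{Step 4: Reading forbidden sets off one sample.}
For a given $t$ there are $\exp(O(M_t\log N/R))$ possible advice tuples. So some subfamily $\cF_1$ shares one tuple and satisfies
\begin{equation}\label{eq:cost1}
|\cF_1|\ge\exp(-O(M\log N/R))\,|\cF|,\qquad\text{where }M:=M_t .
\end{equation}
The functions $f_x$ are the same for all members of $\cF_1$. The pairs and their weights still depend on $F$.

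Now draw $F$ uniformly from $\cF_1$, let $S$ be a $Q$-random subset of $F$, and let $W$ be a $(q/Q)$-random subset of $S$. For any possible value $S'$ of $S$, say that $S'$ \emph{excludes} $x$ if $\bP[x\in F\mid S=S']\le\eta$. Given $S$, the sets $W$ and $F$ are independent. Hence, by \eqref{eq:valid},
\begin{equation}\label{eq:tower}
\E\sum_xf_x(W)\,\ind{S\text{ does not exclude }x}\ \le\ \frac1\eta\,\E\sum_xf_x(W)\,\ind{x\in F}\ =\ o(\eta)\,g .
\end{equation}

Call a pair $(x,I)$ \emph{bad} if $S\cup I$ does not exclude $x$. Fix $F$. Conditioning on $I\subseteq W$ forces $I\subseteq S$ and does not change the law of $(W\setminus I,S\setminus I)$. So by \eqref{eq:decomp}, and then by \cref{lem:smooth} on $F\setminus I$,
\begin{align*}
\E\Big[\sum_xf_x(W)\ind{S\text{ does not exclude }x}\ \Big|\ F\Big]
&\ge\sum_{(x,I)}q^{|I|}\,\E\big[h_{x,I}(W\setminus I)\,\ind{(x,I)\text{ is bad}}\mid F\big]\\
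&\ge\sum_{(x,I)}w(x,I)\big(\bP[(x,I)\text{ is bad}\mid F]-o(\eta)\big).
\end{align*}
The weights sum to at most $2g$. Comparing with \eqref{eq:tower}, the expected total weight of bad pairs is $o(\eta)g$. So with probability $1-o(1)$ it is less than $\eta g$.

With probability at least $3/4$ we have $|S|\le4QN$, and there are at most $(N+1)^{4QN}$ sets of this size. We can therefore fix an outcome $(F_0,S_0)$ in which the bad pairs have total weight less than $\eta g$ and
\begin{equation}\label{eq:cost2}
\bP[S=S_0]\ge\exp(-O(QN\log N)).
\end{equation}

Using the pairs of $F_0$, we choose $k_0:=\lfloor M/j\rfloor$ disjoint sets $T_1,\dots,T_{k_0}\subseteq\Omega\setminus A$ greedily. Let $U$ be the union of the sets chosen so far, so $|U|\le M$. Since $(A,M)$ is wide, there is a pair $(x,I)$ that is not bad, with $x\notin A$ and $(\{x\}\cup I)\cap U=\emptyset$. Take $T:=(\{x\}\cup I)\setminus A$ as the next set. It is nonempty and has size at most $j$.

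Every $F\in\cF_1$ has $F\cap A=F_0\cap A\supseteq I\cap A$. So $T\subseteq F$ implies $\{x\}\cup I\subseteq F$. The posterior of $F$ given $S=S'$ is proportional to $\ind{S'\subseteq F}(1-Q)^{|F|}$. Thus conditioning on $S=S_0$ and $I\subseteq F$ gives the same law for $F$ as conditioning on $S=S_0\cup I$. Since $(x,I)$ is not bad,
\[
\bP[T\subseteq F\mid S=S_0]\ \le\ \bP[x\in F\mid S=S_0,\ I\subseteq F]\ =\ \bP[x\in F\mid S=S_0\cup I]\ \le\ \eta .
\]

By Markov's inequality, at least a fraction $\frac12\bP[S=S_0]$ of $\cF_1$ contains at most $2\eta k_0$ of the sets $T_i$. Among these members, let $\cF'$ be the largest group that contain exactly the same sets $T_i$. This loses a factor of at most $(N+1)^{2\eta k_0}$. The other $k\ge k_0/2$ sets are contained in no member of $\cF'$. By \eqref{eq:cost1} and \eqref{eq:cost2},
\[
\ln\frac{|\cF|}{|\cF'|}=O(\log N)\Big(\frac MR+QN+\eta M\Big)=O\Big(\frac{M\log N}{R}\Big)\le kN^{-c},
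\qquad c:=\frac{\delta}{20jP}.
\]
This proves \cref{lem:cheap}, and with it \cref{thm:containers}.

\section{Upper Bound Proof}\label{sec:upper}

We now check that local covers give testers. We use the uniform convergence theorem \cite[Theorem 6.8]{SB14}, under its usual measurability conditions. It provides an absolute constant $C_0$ such that, if $\cH$ has VC dimension $d\ge1$ and $N\ge C_0d/\epsilon^2$, then with probability at least $0.9$ the empirical errors of all $h\in\cH$ on $N$ examples are within $\epsilon/2$ of their true errors.

\begin{theorem}\label{thm:upper}
Let $\cH$ have VC dimension $d\ge1$ and let $N\ge C_0d/\epsilon^2$. Suppose that $\cH$ has a $(j,\epsilon/4)$-local cover of size at most $e^{\ell}$ on every list of $N$ points. Then the trivial tester is an $\epsilon$-tester, with one-sided error, when given
\[
m=\Big\lceil 10N\Big(\frac{4j(\ell+3)}{\epsilon N}\Big)^{1/j}\Big\rceil\quad\text{samples.}
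\]
\end{theorem}

\begin{proof}
Let $f$ be $\epsilon$-far from $\cH$. Draw $N$ examples, and let $\pi$ be the pattern of their labels. With probability at least $0.9$ we have $\dist(\pi,\cH)\ge\epsilon/2$. Assume that this holds. Put $p:=(4j(\ell+3)/(\epsilon N))^{1/j}$. If $p\ge1$, then $m\geq N$ and we are done.

For each rulebook $\cG$ in the cover, take a maximal collection of disjoint members of $\cG$ contained in $\pi$. Erasing them from $\pi$ leaves a pattern that obeys $\cG$. By soundness, the collection has at least $\epsilon N/(4j)$ members. A $p$-random subset of the examples contains none of them in full with probability at most $\exp(-p^j\epsilon N/(4j))=e^{-\ell-3}$.

By a union bound, with probability at least $1-e^{-3}$ the subset violates every rulebook, and then it is inconsistent with every $h\in\cH$. With probability at least $0.9$ the subset has size at most $m$. It was chosen independently of the examples, so $m$ independent examples are inconsistent with $\cH$ with probability at least $1-0.1-e^{-3}-0.1>2/3$.
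\end{proof}

\subsection{Completing the Characterization}

\begin{proof}[Proof of \cref{thm:main}]
Assume (a), with $\delta<1$, and fix $\epsilon$ and $K$. Let $N=\lceil Kd_n\rceil$ and $C=C(\delta/2)$. For large $n$, the $(\epsilon/C)$-tester uses at most $N^{1-\delta/2}$ samples, so \cref{thm:structure} gives the cover. For the finitely many remaining $n$, the cover with one rulebook per restriction has bounded size.

Assume (b). Apply it with accuracy $\epsilon/4$ and $K=C_0/\epsilon^2$. Then \cref{thm:upper} gives $m=O_\epsilon(d_n^{1-\delta'/j})$.
\end{proof}

\begin{remark}[The locality is optimal]\label{rem:tight}
Fix $k\ge2$ and split a domain of $N$ points into groups of size $k$. Let $\cH$ consist of the functions that are not identically $+1$ on any group, so $d=N(1-1/k)$. On any list of points, a single $k$-local rulebook is a cover. By \cref{thm:upper}, $O_\epsilon(d^{1-1/k})$ samples suffice, so (a) holds with $\delta=1/k$.

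Now let $j<k$, and consider a $\frac1{2k}$-sound $j$-local rulebook on the whole domain. The all-$(+1)$ pattern is at distance $1/k$ from $\cH$, so it contains $\Omega_k(N)$ disjoint forbidden patterns. We can choose $\Omega_k(N)$ of them so that no two touch the same group. A uniformly random member of $\cH$ contains each of these independently, with probability $\Omega_k(1)$. So the rulebook is obeyed by only an $e^{-\Omega_k(N)}$ fraction of $\cH$, and (b) requires $j\ge1/\delta$.
\end{remark}

\subsection*{Disclosure of AI Use}

The results, proofs and text of this paper were produced by an AI system.

\begin{thebibliography}{CFHPS26}

\bibitem[BFH21]{BFH21} E.~Blais, R.~Ferreira Pinto Jr., and N.~Harms. VC dimension and distribution-free sample-based testing. In \emph{STOC}, 2021.

\bibitem[BHK26]{BHK26} L.~Beretta, N.~Harms, and C.~Koch. Feature selection and junta testing are statistically equivalent. In \emph{SODA}, 2026.

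\bibitem[BMS15]{BMS15} J.~Balogh, R.~Morris, and W.~Samotij. Independent sets in hypergraphs. \emph{Journal of the AMS}, 2015.

\bibitem[BS23]{BS23} E.~Blais and C.~Seth. Testing graph properties with the container method. In \emph{FOCS}, 2023.

\bibitem[CFHPS26]{CFHPS26} X.~Chen, R.~Ferreira Pinto Jr., N.~Harms, S.~Patel, and R.~A.~Servedio. Distribution-free halfspace testing with samples. arXiv:2608.11346, 2026.

\bibitem[CS24]{CS24} M.~Campos and W.~Samotij. Towards an optimal hypergraph container lemma. Preprint, 2024.

\bibitem[ER60]{ER60} P.~Erd\H{o}s and R.~Rado. Intersection theorems for systems of sets. \emph{Journal of the London Mathematical Society}, 1960.

\bibitem[Fei26]{Fei26} Y.~Fei. Testing properties of edge distributions. arXiv:2603.22702, 2026.

\bibitem[FH26]{FH26} R.~Ferreira Pinto Jr.\ and N.~Harms. Testing support size more efficiently than learning histograms. \emph{TheoretiCS}, 2026.

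\bibitem[FLV15]{FLV15} E.~Fischer, O.~Lachish, and Y.~Vasudev. Trading query complexity for sample-based testing and multi-testing scalability. In \emph{FOCS}, 2015.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{Journal of the ACM}, 1998.

\bibitem[GR16]{GR16} O.~Goldreich and D.~Ron. On sample-based testers. \emph{ACM Transactions on Computation Theory}, 2016.

\bibitem[KLLM24]{KLLM24} P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer. Hypercontractivity for global functions and sharp thresholds. \emph{Journal of the AMS}, 2024.

\bibitem[KLM23]{KLM23} N.~Keller, N.~Lifshitz, and O.~Marcus. Sharp hypercontractivity for global functions. Preprint, 2023.

\bibitem[KZ24]{KZ24} A.~Kupavskii and D.~Zakharov. Spread approximations for forbidden intersections problems. \emph{Advances in Mathematics}, 2024.

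\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[RRSS09]{RRSS09} S.~Raskhodnikova, D.~Ron, A.~Shpilka, and A.~Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM Journal on Computing}, 2009.

\bibitem[SB14]{SB14} S.~Shalev-Shwartz and S.~Ben-David. \emph{Understanding Machine Learning}. Cambridge University Press, 2014.

\bibitem[ST15]{ST15} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Inventiones Mathematicae}, 2015.

\bibitem[Wan26]{Wan26} Q.~Wang. Optimal support size testing. arXiv:2610.18723, 2026.

\end{thebibliography}

\appendix

\section{Technicalities for Completing the Structure Theorem}\label{app:tech}

\subsection{Two-Sided Testers (\cref{lem:twosided})}

Let $p=N^{-\delta/2}$, and suppose that a $p$-random restriction of $\pi$ is consistent with $\cH$ with probability greater than $1/2$. By repetition, we may assume that the tester errs with probability at most $0.01$ and uses $m=\Theta(N^{1-\delta})$ samples.

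\paragraph*{Two weight distributions.}
Let $k=\lceil4/\delta\rceil$ and $L=C_1/p$, where $C_1$ is a large constant depending on $k$. For each of the $k+2$ nodes $z\in\{0,1,L,2L,\dots,kL\}$, put
\[
\omega_z:=\prod_{z'\ne z}(z-z')^{-1}.
\]
By Lagrange interpolation, $\sum_z\omega_zz^i=0$ for $0\le i\le k$. Let $A$ be distributed proportionally to $|\omega_z|$ on the nodes where $\omega_z$ has the sign of $\omega_0$. Let $B$ be distributed in the same way on the other nodes. Then $A$ and $B$ have the same first $k$ moments, and $B\ge1$.

The numbers $\omega_0$ and $\omega_1$ have opposite signs. Also $|\omega_0|=1/(k!L^k)$ and $|\omega_{iL}|=O_k(L^{-k-1})$. Hence
\[
\bP[A\ne0]=O_k(1/L)\le p,\qquad 1\le\E A=\E B\le C_2,
\]
where $C_2$ depends only on $k$.

\paragraph*{Indistinguishability.}
Give the positions of $\dom\,\pi$ independent weights, all distributed as $A$ or all distributed as $B$. Put $\tau=8m/(\epsilon N)$. For a position $i$ of weight $z$, create a $\mathrm{Poisson}(\tau z)$ number of copies of the example $(x_i,\pi(i))$. Shuffle the copies and give the first $m$ to the tester.

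There are at least $\epsilon N/2$ positions. By Chebyshev's inequality, with probability $1-o(1)$ the total weight is at least $\epsilon N/4$ and there are at least $m$ copies. Given the weights and that there are enough copies, the tester receives independent examples from the normalized weights.

All Poisson rates are at most $u:=\tau kL=O(N^{-\delta/2})$. Expand the Poisson probabilities as power series in the rate. The terms of degree at most $k$ have equal expectations under $A$ and $B$. So the two laws of a single count are within total variation distance $O(u^{k+1})$, and the two experiments are within $O(Nu^{k+1})=o(1)$.

\paragraph*{The contradiction.}
Under $A$, the positions of nonzero weight can be coupled to lie inside a $p$-random set. With probability greater than $1/2$, their labels therefore come from a member of $\cH$. So the tester accepts with probability at least $0.49-o(1)$.

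Under $B$, the labels come from a function, because $\pi$ is proper. Every $h\in\cH$ errs on weight at least $\epsilon N/2$. With probability at least $0.9$ the total weight is at most $10C_2N$, and then the distance from $\cH$ exceeds $\epsilon/C$ for $C:=21C_2$. So the tester accepts with probability at most $0.11+o(1)$. This contradicts indistinguishability. \qed

\subsection{Smoothing (\cref{lem:smooth})}

We need a weak form of the level-$d$ inequality for global functions. Stronger forms appear in \cite{KLLM24,KLM23}, and the short proof below follows their method.

Let $W$ be $q$-random with $q\le1/2$. Write $\chi_y=(\ind{y\in W}-q)/\sqrt{q(1-q)}$ and $\chi_T=\prod_{y\in T}\chi_y$. For $g=\sum_T\hat g(T)\chi_T$, let $g^{=d}$ be its part of degree $d$, and let $\partial_Jg:=\sum_{T\supseteq J}\hat g(T)\chi_{T\setminus J}$. Fix an even integer $s\ge4$. In this subsection $d$ denotes a degree, and $C$ denotes constants depending only on $d$ and $s$.

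\paragraph*{A moment inequality.}
We claim that if $g$ is homogeneous of degree $d$, then
\begin{equation}\label{eq:moment}
\|g\|_s\le C\,\Lambda,\qquad\text{where }\Lambda:=\max_J\,q^{-|J|/2}\|\partial_Jg\|_2 .
\end{equation}
Put $\sigma=q^{1-s/2}$. For $2\le i\le s$ we have $\E|\chi_y|^i\le q^{1-i/2}$. By the weighted AM--GM inequality, $|a|^{s-i}|b|^iq^{1-i/2}\le a^{s-2}b^2+\sigma b^s$ for all real $a,b$. So, for a uniformly random sign $\xi$,
\[
\E(a+2^{-s}\chi_yb)^s\le a^s+a^{s-2}b^2+\sigma b^s\le\E(a+\xi b)^s+\sigma b^s .
\]
Apply this to each variable in turn. Then use Bonami's inequality \cite[Theorem 9.21]{OD14}, which says that a polynomial of degree at most $d$ in uniform signs has $s$-norm at most $(s-1)^{d/2}$ times its $2$-norm. We get
\[
\|g\|_s^s\le C\sum_J\sigma^{|J|}\|\partial_Jg\|_2^s\le C\Lambda^{s-2}\sum_J\|\partial_Jg\|_2^2=C\Lambda^{s-2}2^d\|g\|_2^2\le C2^d\Lambda^s ,
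\]
which proves \eqref{eq:moment}.

\paragraph*{A level-$d$ inequality.}
Let $0<\beta_0\le1$, $\beta\ge\beta_0$ and $r\geq 1$. Suppose that $h$ takes values in $[0,1]$ and $\E h(W\cup J)\le r^{|J|}\beta$ for all $J$. We show by induction on $d$ that
\begin{equation}\label{eq:level}
\|h^{=d}\|_2\le Cr^d\beta\,\beta_0^{-d/s}.
\end{equation}
The case $d=0$ is immediate. For $d\geq 1$, let $g=h^{=d}$ and take $J$ with $1\le|J|\le d$.

The function $\partial_Jh$ equals $(q(1-q))^{|J|/2}$ times a signed sum of the $2^{|J|}$ restrictions of $h$ obtained by fixing $W\cap J$. Each restriction satisfies the hypothesis with $(2r)^{|J|}\beta$ in place of $\beta$. Since $\partial_Jg=(\partial_Jh)^{=d-|J|}$, induction gives
\[
q^{-|J|/2}\|\partial_Jg\|_2\le Cr^d\beta\,\beta_0^{-(d-1)/s}.
\]
By H\"older's inequality and \eqref{eq:moment},
\[
\|g\|_2^2=\E[hg]\le\beta^{1-1/s}\|g\|_s\le C\beta\,\beta_0^{-1/s}\max\big\{\|g\|_2,\ r^d\beta\,\beta_0^{-(d-1)/s}\big\},
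\]
and \eqref{eq:level} follows.

\paragraph*{Proof of the lemma.}
Conditioning on $S$ maps each $\chi_y$ to $\sqrt\rho$ times the corresponding $Q$-biased character, where
\[
\rho=\frac{q(1-Q)}{Q(1-q)}\le N^{-\delta/3}.
\]
Hence $\mathrm{Var}\big(\E[h(W)\mid S]\big)=\sum_{d\ge1}\rho^d\|h^{=d}\|_2^2$.

Take $s\ge400/\delta$, $\beta=\alpha$ and $\beta_0=N^{-2}$ in \eqref{eq:level}. Each term with $d\le\lceil9/\delta\rceil$ is at most
\[
C\big(N^{-\delta/3}\cdot N^{\delta/6}\cdot N^{\delta/100}\big)^d\alpha^2\le CN^{-0.15\delta}\alpha^2 .
\]
The remaining terms sum to at most $N^{-3}\,\E h^2\le N^{-3}\alpha\le\alpha^2/N$. So the standard deviation of $\E[h(W)\mid S]$ is $O(N^{-0.075\delta})\,\alpha$. This is $o(\eta)\,\alpha$, because $\eta=N^{-0.05\delta}$. \qed

\end{document}
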